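\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Conj}[Th]{Conjecture}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Art}{\operatorname{Art}}
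\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\vb}{{\bar v}}

\begin{document}
\title[Local-global compatibility without a nilpotent ideal]{Local-global compatibility at $p\neq\ell$ for torsion automorphic forms, without a nilpotent ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any totally real or CM field. We show that the Hecke algebras acting on the $\Z/\ell^m$-cohomology of $\GL_n/F$ carry Galois determinants compatible with the local Langlands correspondence at every finite place $v\nmid\ell$. No nilpotent ideal is divided out, and there is no condition on $\ell$, on $v$, on the level or on the maximal ideal. The determinants also satisfy every polynomial identity that a type at $v$ imposes on Galois representations, including those that bound the monodromy. This strengthens a theorem of Hevesi. The main step extends cohomology classes from the cusps of a Shimura variety to a perfectoid neighbourhood.
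\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix a number field $F$, an integer $n\geq1$ and a prime $\ell$. For $F$ totally real or CM, Harris--Lan--Taylor--Thorne \cite{HLTT16} and Scholze \cite{Sch15} attached an $\ell$-adic Galois representation to each regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$. Varma \cite{Var24} determined its restriction to each place $v\nmid\ell$ up to semisimplification, and bounded the monodromy. The method of Calegari--Geraghty \cite{CG18} needs the same information for torsion classes in the cohomology of the locally symmetric spaces $X_K$ of $\GL_n/F$. We recall how Hevesi \cite{Hev26} formulates this.

For a finite place $v\nmid\ell$, let $\ZZ_v$ be the centre of the category of smooth $\Z_\ell[\GL_n(F_v)]$-modules. By Helm--Moss \cite{HM18}, each element $w$ of the Weil group $W_{F_v}$ has a polynomial $P_w(X)\in\ZZ_v[X]$ which acts on every irreducible $\Ql$-representation $\pi$ as $\det(1-X\rec^T(\pi)(w))$. For a finite set $S$ containing the set $S_\ell$ of $\ell$-adic places, let $\T^S(K,m)$ be the image of $\bigotimes_{v\notin S}\ZZ_v$ in $\End(H^*(X_K,\Z/\ell^m))$.

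\begin{Conj}[{\cite[Conjecture 1.4]{Hev26}}]\label{conj}
Let $S_\ell\subset S_{\rm avoid}\subset S_{\rm bad}$ be finite sets of finite places, let $K=\prod_vK_v$ be neat with $K_v=\GL_n(\mathcal O_{F_v})$ outside $S_{\rm bad}$, and let $\mathfrak m$ be a maximal ideal of $\T^{S_{\rm bad}}(K,m)$. For some ideal $I$, nilpotent of order bounded in terms of $n$ and $[F:\Q]$, there is a continuous $n$-dimensional determinant $D$ of $G_{F,S_{\rm bad}}$ over $\T^{S_{\rm avoid}}(K,m)_{\mathfrak m}/I$ with
\begin{equation}\label{lgc}
D(1-Xw)=P_w(X)\qquad\text{for all }v\notin S_{\rm avoid}\text{ and }w\in W_{F_v}.
\end{equation}
\end{Conj}

In \cite{Hev26}, condition \eqref{lgc} is written as an equality of local determinants, which is equivalent. One expects that $I$ can be taken to be zero; see the introduction of \cite{NT16}. The closest earlier results are the following.
\begin{itemize}
\item Scholze \cite{Sch15} constructs $D$, modulo a nilpotent ideal, for $F$ totally real or CM, with \eqref{lgc} at almost all places. For non-Eisenstein $\mathfrak m$, Newton--Thorne \cite{NT16} obtain $I^4=0$ over CM fields, and \cite{CGH20} obtains $I=0$ when $\ell$ splits completely in $F$. These results concern unramified places.
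\item For non-Eisenstein $\mathfrak m$ and certain Iwahori and parahoric levels at split places, compatibility modulo a nilpotent ideal is proved in \cite[Theorem 3.1.1]{ACC23} and \cite[Theorem 7.7]{MT23}.
\item Hevesi \cite[Theorems 1.6 and 4.1]{Hev26} proves Conjecture \ref{conj} for all $K$ and $\mathfrak m$ under three hypotheses. The field $F$ is CM and contains an imaginary quadratic field. The set $S_{\rm avoid}$ is stable under complex conjugation and satisfies a condition coming from base change. Every place of $S_{\rm bad}\setminus S_{\rm avoid}$ lies over a prime that splits in an imaginary quadratic subfield.
\end{itemize}

\subsection{Results of this paper}
We remove the three hypotheses and the ideal $I$, and we include totally real fields.

\begin{Th}\label{intro}
Let $F$ be totally real or CM. Then Conjecture \ref{conj} holds with $I=0$, for all $S_{\rm avoid}$, $S_{\rm bad}$, $K$, $m$ and $\mathfrak m$. The same is true for the Hecke algebras acting on $R\Gamma(X_K,\Z/\ell^m)$ and $R\Gamma_c(X_K,\Z/\ell^m)$ in the derived category, and on interior cohomology.
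\end{Th}

This is a special case of Theorem \ref{main}, which is stronger in two ways. First, $K$ need not be neat, and the coefficients may be any bounded complex of smooth $K$-modules, finite free over $\Z/\ell^m$. This covers all weights, completed cohomology, and the equivariant complexes used in patching. Second, \eqref{lgc} does not see monodromy, whereas Theorem \ref{main} shows that $D$ satisfies every polynomial identity forced by the level and the coefficients at $v$. For non-Eisenstein ideals this takes the following form. We write $\pi(\rho)$ for the irreducible representation attached to a local Galois representation $\rho$.

\begin{Cor}\label{cor}
Let $F$ be totally real or CM, let $K=\prod_vK_v$ be neat, and let $v\nmid\ell$. Let $\sigma_v$ be a smooth representation of $K_v$ on a finite free $\Z_\ell$-module. Let $A$ be a local factor of the Hecke algebra acting on $R\Gamma(X_K,\sigma_v/\ell^m)$ in the derived category, and assume that its residual Galois representation is absolutely irreducible. Then there is a continuous representation $\rho_A:G_F\to\GL_n(A)$ satisfying \eqref{lgc} at all finite places prime to $\ell$. Moreover, in the moduli scheme of framed $L$-parameters over $\Z_\ell$, the $A$-point $\rho_A|_{W_{F_v}}$ lies on the reduced Zariski closure of
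\[
\{\rho:G_{F_v}\to\GL_n(\Ql)\mid(\pi(\rho)\otimes\sigma_v)^{K_v}\neq0\}.
\]
\end{Cor}

\begin{Rem}
We use the endoscopic classification for $\Sp_{2n}$ and $U(n,n)$ \cite{Art13,Mok15}. The results on which those works were conditional are supplied by the preprints \cite{AGIKMS24} and \cite{HD26}. The classification enters only through Theorem \ref{galois}. We prove nothing for other number fields, where Conjecture \ref{conj} remains open, nor at the places above $\ell$, for which see \cite{AHTW26}.
\end{Rem}

We outline the proof. As in \cite{HLTT16,Sch15}, we view $\GL_n/F$ as the Siegel Levi subgroup of $\tG=U(n,n)$ or $\Sp_{2n}$. The nilpotent ideals in \cite{Sch15,Hev26} come from long exact sequences and spectral sequences, because the property of being congruent to cusp forms does not pass to extensions. We use only subquotients of a single complex. There are three steps.
\begin{enumerate}
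\item The cohomology of $X_K$ occurs in the stalks of $Rj_*$ at the zero-dimensional cusps of the minimal compactification for $\tG$. Scholze's anticanonical neighbourhood of these cusps becomes affinoid perfectoid along a tower in which the level for $\GL_n$ does not change. This lets us extend every class from the cusps to the neighbourhood, with $\mathcal O^+/\ell^m$-coefficients. By duality, the class is then detected by a cohomology group with supports, which is computed by one complex of cusp forms (Theorem \ref{cong}).
\item At ramified places, split or not, we pass to Jacquet modules, on which the integral Bernstein centre of the Levi subgroup acts. This gives a determinant of dimension $2n$ or $2n+1$ with the expected restrictions to Weil groups.
\item We twist by the universal character of the cyclotomic $\Z_\ell$-extension. This splits off an $n$-dimensional factor (Lemma \ref{key}). It also turns a certain resultant into a non-zero-divisor, which lets us carry the local identities from characteristic $0$ to that factor.
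\end{enumerate}

Several ingredients are borrowed. The \v Cech complex of cusp forms is Scholze's, and its use at the level of complexes is due to \cite{NT16}. Intermediate infinite levels were used against the nilpotent ideal in \cite{CGH20}, through a different vanishing theorem. Step (1) is close in spirit to the use of the affine ordinary locus in \cite{HLTT16}. The positive Hecke operators of step (2) are used as in \cite{ACC23,Hev26}, and resultants appear for a similar purpose in \cite[\S3]{ACC23}. Separating factors by twisting goes back to \cite{HLTT16} and \cite[\S V.3]{Sch15}.

\section*{Notation and Conventions}
From now on $F$ is totally real or CM, with maximal totally real subfield $F^+$. Let $c\in G_{F^+}$ be a complex conjugation if $F\neq F^+$, and let $c=1$ otherwise. The place of $F^+$ below $v$ is $\vb$, and $q_v$ is the size of the residue field at $v$. We view $W_{F_v}\subset G_{F_v}$ inside $G_F$ through any place of $\overline F$ above $v$. By Chebotarev's theorem, the union of all these Weil groups, for $v$ outside any given finite set, is dense in $G_F$.

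The Artin map sends uniformisers to geometric Frobenius elements, $\mathrm{val}:W_{F_v}\to\Z$ is the resulting valuation, and $\epsilon$ is the $\ell$-adic cyclotomic character. We fix an isomorphism $\Ql\cong\mathbf C$ and put $\rec^T(\pi)=\rec(\pi\otimes|\det|^{(1-n)/2})$. The representation $\pi(\rho)$ is defined by $\rec^T(\pi(\rho))=\mathrm{WD}(\rho)^{F\text{-ss}}$. Parabolic induction and Jacquet modules are unnormalised unless we say otherwise. We put $\Lambda=\Z/\ell^m$ and $\T=\bigotimes_{v\nmid\ell}\ZZ_v$.

\section{Determinants and the local Langlands correspondence}
\subsection{Reminder on determinants}
Let $D$ be a determinant of a group or monoid $\mathcal G$ over a ring $A$, in the sense of \cite{Che14}. Write $D(1-Xy)=\sum_j(-1)^j\lambda_j^D(y)X^j$. We use the following facts \cite[Lemmas 1.12, 1.19, 1.21 and Corollary 1.14]{Che14}.
\begin{itemize}
\item[(D1)] By Amitsur's formula, $D(\sum t_ig_i)$ is a universal integral polynomial in the $t_i$ and in the values of the $\lambda_j^D$ on words in the $g_i$. So $D$ is determined by the functions $\lambda^D_j$ on $\mathcal G$. It descends to any subring containing their values, and to any quotient of $\mathcal G$ through which they factor.
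\item[(D2)] $D$ factors through $A[\mathcal G]/\ker D$, and every element of this algebra satisfies its characteristic polynomial.
\end{itemize}

\subsection{The semisimple correspondence in families}
\begin{Th}[{\cite{HM18}; see \cite[\S2.2]{Hev26}}]
For $v\nmid\ell$ there is an $n$-dimensional determinant $D_v$ of $W_{F_v}$ over $\ZZ_v$ such that $P_w(X):=D_v(1-Xw)$ acts as $\det(1-X\rec^T(\pi)(w))$ on each irreducible smooth $\Ql$-representation $\pi$ of $\GL_n(F_v)$.
\end{Th}

\begin{Lemma}\label{local}
Let $\ZZ'$ be the image of $\ZZ_v$ in the Hecke algebra of a compact open subgroup of $\GL_n(F_v)$.
\begin{enumerate}
\item For a homomorphism from $\ZZ'$ to a finite ring $A$, the function $w\mapsto P_w\in A[X]$ factors through a finite quotient of $W_{F_v}$.
\item Let $\chi$ be an unramified character of $W_{F_v}$ with values in a $\Z_\ell$-algebra. Twisting by $\chi\circ\Art\circ\det$ takes $P_w(X)\in\ZZ'[X]$ to $P_w(\chi(w)X)$.
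\item The anti-involution $g\mapsto g^{-1}$ takes $P_w(X)$ to $P_{w^{-1}}(\epsilon(w)^{1-n}X)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Identities in $\ZZ'$ can be checked on irreducible $\Ql$-representations, and only finitely many inertial classes are involved. So over $\ZZ'$ the determinant $D_v$ factors through $W_{F_v}/I'$, with $I'$ open in the inertia group. This quotient has a central cyclic subgroup of finite index. By (D2), $A[W_{F_v}]/\ker D_v$ is then finite, which gives (1). Since $\rec^T$ commutes with unramified twists, the coefficient of $X^j$ in $P_w$ is supported on the $g$ with $\mathrm{val}(\det g)=j\,\mathrm{val}(w)$. This gives (2). Part (3) follows from $\rec^T(\pi^\vee)=\rec^T(\pi)^\vee\otimes\epsilon^{1-n}$.
\end{proof}

\subsection{The key lemma}
The following variant of the argument in \cite[\S V.3]{Sch15} needs only one $\Z_\ell$-extension. Let $\Gamma\cong\Z_\ell$, written multiplicatively.

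\begin{Lemma}\label{key}
Let $A$ be a finite commutative $\Lambda$-algebra, $\mathcal G$ a profinite group and $\chi:\mathcal G\to\Gamma$ a continuous surjective homomorphism. Let $\tD$ be a continuous determinant of $\mathcal G$ over $A[[\Gamma]]$, of dimension $N\geq2n$. Suppose that for all $g$ in a dense subset
\begin{equation}\label{factor}
\tD(1-Xg)=P(\chi(g)X)\,E(X)\,P'(\chi(g)^{-1}X)
\end{equation}
for some $P,E,P'\in1+XA[X]$ of degrees at most $n$, $N-2n$ and $n$. Then there is a continuous $n$-dimensional determinant $D$ of $\mathcal G$ over $A$ such that $D(1-Xg)=P(X)$ whenever $\chi(g)\neq1$ and \eqref{factor} holds.
\end{Lemma}
\begin{proof}
The abstract group ring $A[\Gamma]$ injects into $A[[\Gamma]]$. So multiplicatively independent elements of $\Gamma$ are algebraically independent over $A$.

\emph{Step 1.} There are finitely many triples $(P,E,P')$, and each satisfies \eqref{factor} on a closed set of $g$. So every $g$ admits such a triple. Let $\mathcal G^\circ=\mathcal G\setminus\ker\chi$. For $g\in\mathcal G^\circ$, replace $X$ by $\chi(g)^{-1}X$ in \eqref{factor} and set the variable $\chi(g)^{-1}$ equal to $0$. The result is $P$, which is therefore unique; call it $P_g$. The function $g\mapsto P_g$ on $\mathcal G^\circ$ has finitely many fibres, all closed, so it is locally constant. As $\tD(g)$ is a unit, so is the coefficient of $X^n$ in $P_g$.

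\emph{Step 2.} Call a tuple $\mathbf g=(g_1,\dots,g_s)$ \emph{generic} if the elements $Y_i=\chi(g_i)^{-1}$ are multiplicatively independent. Generic tuples are dense in $\mathcal G^s$, because $\chi$ is open and open subsets of $\Gamma$ are uncountable. For generic $\mathbf g$, pull $\tD$ back to the free monoid on $x_1,\dots,x_s$ by $x_i\mapsto Y_ig_i$. For a non-empty word $\omega$ we get the polynomial
\[
P_{\omega(\mathbf g)}(X)\,E(\omega(Y)X)\,P'(\omega(Y)^2X),
\]
with $E,P'$ depending on $\omega$. By (D1) the pullback is defined over the polynomial ring $A[Y_1,\dots,Y_s]$. Setting all $Y_i=0$ gives an $N$-dimensional determinant $D_{\mathbf g}$ of the free monoid over $A$, with $D_{\mathbf g}(1-X\omega)=P_{\omega(\mathbf g)}(X)$ for all non-empty $\omega$.

\emph{Step 3.} We extend $g\mapsto P_g$ to $\mathcal G$. Let $b=(|A|^N)!$ and let $(g,h)$ be generic. By (D2), modulo $\ker D_{(g,h)}$ the element $x_2$ generates an $A$-algebra with at most $|A|^N$ elements. So $x_2^b=x_2^{2b}$ there, and $P_{gh^b}=P_{gh^{2b}}$. Replacing $g$ by $gh^{-b}$ gives $P_g=P_{gh^b}$ for all generic pairs. By density this holds whenever $g$ and $gh^b$ lie in $\mathcal G^\circ$. Now fix $h\in\mathcal G^\circ$. The functions $P_g$ on $\mathcal G^\circ$ and $P_{gh^b}$ on $\mathcal G^\circ h^{-b}$ glue to a locally constant function on $\mathcal G$. It factors through a finite quotient $\overline{\mathcal G}$.

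\emph{Step 4.} Choose a generic tuple $\mathbf g$ consisting of one lift of each element of $\overline{\mathcal G}$. By (D1), $D_{\mathbf g}$ descends to the monoid $\{1\}\sqcup\overline{\mathcal G}$ obtained by adjoining a new identity. Let $e$ be the identity of $\overline{\mathcal G}$. Then $D(y)=D_{\mathbf g}(1-e+y)$ is a multiplicative polynomial law on $A[\overline{\mathcal G}]$, with $D(e)=1$ and $D(e-Xg)=P_g(X)$. The polynomial $D(Xe)=P_e(1-X)$ is multiplicative in $X$, so its coefficients are orthogonal idempotents. The coefficient of $X^n$ is a unit, hence $D(Xe)=X^n$. Thus $D$ is homogeneous of degree $n$, and it is the required determinant.
\end{proof}

\section{Preliminaries on the cohomology of locally symmetric spaces}
\subsection{The general linear group}
Let $G=\mathrm{Res}_{F/\Q}\GL_n$ and $X^G=G(\R)/K_\infty\R_{>0}$, with $K_\infty$ maximal compact. Put $X_K=G(\Q)\backslash X^G\times G(\A_f)/K$. Let $\mathcal C^\bullet$ be the complex of smooth vectors in
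\[
\Hom_{G(\Q)}\bigl(C_\bullet(X^G),\mathrm{Maps}(G(\A_f),\Lambda)\bigr),
\]
where $C_\bullet$ denotes singular chains and $G(\A_f)$ acts by right translation. For neat $K'$, the $K'$-invariants of $\mathcal C^\bullet$ are the singular cochains of $X_{K'}$. Let $\mathcal C_c^\bullet$ be the subcomplex of cochains with compact support.

Let $K=\prod_vK_v$ be any compact open subgroup. A \emph{coefficient system} is a bounded complex $\sigma$ of smooth $\Lambda[K]$-modules that are finite free over $\Lambda$. We put
\[
H^a_{(c)}(X_K,\sigma)=H^a(K,\mathcal C_{(c)}^\bullet\otimes\sigma).
\]
This is $H^a(K/K',R\Gamma_{(c)}(X_{K'},\sigma))$ for any neat open normal subgroup $K'$. It is a finite group, and $\T$ acts on it through the action on the smooth representations $\mathcal C^\bullet_{(c)}$.

\subsection{The quasi-split groups and their Hecke algebras}\label{setup}
Equip $F^{2n}$ with the form given by $\left(\begin{smallmatrix}0&1_n\\-1_n&0\end{smallmatrix}\right)$, skew-Hermitian if $F$ is CM and alternating if $F$ is totally real. Let $\tG$ be its isometry group, viewed over $\Q$. Put $N=2n$ in the first case and $N=2n+1$ in the second. Let $\rP=G\ltimes\rU$ be the stabiliser of $F^n\oplus0$, where $G$ is embedded by $g\mapsto\mathrm{diag}(g,{}^t(g^c)^{-1})$. Its modulus character is $\delta_\rP=|\det|^{N-n}$. We write $G_\vb=\prod_{v\mid\vb}\GL_n(F_v)$ and $\tG_\vb$ for the local groups, and $\ZZ_\vb=\bigotimes_{v\mid\vb}\ZZ_v$.

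For $v\nmid\ell$ and $w\in W_{F_v}$, define polynomials over $\ZZ_\vb$ by
\[
Q_w'(X)=(1-\epsilon(w)X)^{N-2n}\,P_{cw^{-1}c^{-1}}\bigl(\epsilon(w)^{N-2n+1}X\bigr),\qquad Q_w=P_wQ'_w.
\]
Fix a Frobenius lift $\varphi\in W_{F_v}$. Put $f_1(X)=X^nP_\varphi(1/X)$ and $f_2(X)=X^{N-n}Q'_\varphi(1/X)$, and form the product of resultants
\[
R_v=\prod_{i=-1}^{1}\mathrm{Res}\bigl(f_1(X),f_2(q_v^iX)\bigr)\in\ZZ_\vb.
\]

\subsubsection*{Levels}
Until the end of \S\ref{sec-cong} we fix the following data.
\begin{itemize}
\item A group $K=\prod_vK_v$, a place $v_0\nmid\ell$, and a coefficient system $\sigma=\sigma_0\otimes_{\Z_\ell}\sigma_1$. Here $\sigma_0$ is a smooth $K_{v_0}$-module, finite free over $\Z_\ell$, and $K_{v_0}$ acts trivially on the coefficient system $\sigma_1$. Any $\sigma$ has this form for almost all $v_0$, with $\sigma_0=\Z_\ell$.
\item An odd prime $p_0\neq\ell$ with $v_0\nmid p_0$.
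\item A $K$-stable $\mathcal O_F$-lattice $L\subset F^n\oplus0$. The trace of our form is a symplectic form over $\Q$. Let $L^\vee\subset0\oplus F^n$ be the lattice dual to $L$. We get an embedding $\tG\subset\Sp_{2g}$, with $g=n[F:\Q]$ and integral structure $L\oplus L^\vee$.
\item An integer $M$ prime to $\ell$, divisible by $p_0$, by $v_0$ and by all primes other than $\ell$ that ramify in $F$. Let $\tK_r\subset\tG(\A_f)$ be the principal congruence subgroup of level $M\ell^r$, and $K_r=\tK_r\cap G(\A_f)$. We take $M$ and $r$ so large that $K_r$ lies in $K$ and acts trivially on $\sigma_0$ and $\sigma_1$.
\end{itemize}
The group $K$ normalises $\tK_r$. Write $\tK=\prod_{\vb\nmid\ell p_0}\tK_\vb$ for the part of $\tK_r$ away from $\ell p_0$. The factor $\tK_\vb$ is hyperspecial if $\vb\nmid M$, and it has an Iwahori decomposition $\overline\rU_0K_{r,\vb}\rU_0$ with respect to $\rP$ if $\vb\mid M$.

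\subsubsection*{Hecke algebras}
Let $\mathcal H_{\rm full}$ be the $\Z_\ell$-Hecke algebra of $(\tG(\A_f^{\ell p_0}),\tK)$. Let $\mathcal H$ be the subalgebra fixed by conjugation by $K$, and let $h\mapsto h^\dagger$ be the anti-involution induced by $y\mapsto y^{-1}$. If the support of $h$ is a union of cosets $y\tK$ with $y\in\rP(\A_f^{\ell p_0})$, we put $\mathcal S(h)=\sum_yh(y)[\bar yK_r]$, where $\bar y$ is the image of $y$ in $G(\A_f)$. At a hyperspecial place this is the unnormalised Satake transform.

\begin{Lemma}\label{centre}
Let $v\nmid\ell$ and $w\in W_{F_v}$, and let $z$ be a coefficient of $Q_w$. There is an element $\tilde z$ of the Bernstein centre of $\tG_\vb$ over $\Ql$ which acts as $z$ on the Jacquet module $\pi_\rU$ of every smooth representation $\pi$. If $\vb\nmid M$, the image of $\tilde z$ in the spherical Hecke algebra has coefficients in $\Z_\ell$, and $\mathcal S$ maps it to the image of $z$.
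\end{Lemma}
\begin{proof}
Let $\tau$ be an irreducible representation of $G_\vb$. Take the parameter of $\tau\delta_\rP^{-1/2}$, compose it with the standard representation of the dual group of $\tG$, and twist by $|\cdot|^{(N-2n+1)/2}$. The polynomial $\det(1-Xw)$ of the result is the value of $Q_w$ on $\tau$. It therefore depends only on the cuspidal support of $\mathrm{Ind}_\rP^{\tG}\tau$. By Bernstein's description of the centre \cite[2.13--2.16]{BD84}, it defines an element $\tilde z$, which we take to be zero on the remaining components. This element acts as $z$ on representations induced from $\rP$ and, by adjunction, on Jacquet modules.

For $\vb\nmid M$ it follows that $\mathcal S(\tilde z)=z$ in the spherical Hecke algebra of $G_\vb$. After adjoining to $\Z_\ell$ a square root of the residue characteristic, the Satake isomorphisms identify $\mathcal S$ with an inclusion between two rings of Weyl group invariants in a group ring. So $\mathcal S$ is injective with torsion-free cokernel over $\Z_\ell$. This gives the integrality.
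\end{proof}

For $\vb\nmid\ell p_0$ we define a subalgebra $\T_\vb^+\subset\ZZ_\vb$ and a homomorphism $t:\T_\vb^+\to\mathcal H$.
\begin{itemize}
\item If $\vb\nmid M$, then $\T_\vb^+$ is generated by the coefficients of the $Q_w$, and $t=\mathcal S^{-1}$.
\item If $\vb\mid M$, call $y\in G_\vb$ positive if $y\rU_0y^{-1}\subset\rU_0$ and $y^{-1}\overline\rU_0y\subset\overline\rU_0$. Let $\T_\vb^+$ consist of the elements whose image in the Hecke algebra of $K_{r,\vb}$ is supported on positive elements. The map $t$ is induced by $[K_{r,\vb}yK_{r,\vb}]\mapsto\delta_\rP(y)[\tK_\vb y\tK_\vb]$, which is multiplicative by \cite[Lemma 2.1.12]{ACC23}. Let $u_\vb\in\T^+_\vb$ be the action of the scalar matrix $p\cdot1_n$, where $p$ is the prime below $\vb$. Then $\T_\vb^+[1/u_\vb]=\ZZ_\vb$.
\end{itemize}
Put $\T^+=\bigotimes_{\vb\nmid\ell p_0}\T_\vb^+$, $u=\prod u_\vb$ and $\T^\flat=\T^+[1/u]$. There is a natural map $\T^\flat\to\T$. For $z\in\T^+$, the element $\mathcal S(t(z))$ is defined and is the image of $z$ in the Hecke algebra of $K_r$.

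Let $\mathcal A$ be the set of cuspidal automorphic representations of $\tG(\A)$ whose archimedean component is in the discrete series. It is stable under contragredients. For $\tpi\in\mathcal A$, write $\tpi^{\tK}$ for the $\tK$-invariants in the part of $\tpi$ away from $\ell p_0\infty$. Let $\T^+$ act through $t$, and define the finite-dimensional $\T^\flat$-module
\[
J(\tpi)=(\tpi^{\tK}\otimes\sigma_0)^{K_{v_0}}[1/u].
\]
By Jacquet's lemma (see \cite[Lemma 2.13]{Hev26}), inverting $u$ replaces each factor $\tpi_\vb^{\tK_\vb}$ with $\vb\mid M$ by the $K_{r,\vb}$-invariants of $(\tpi_\vb)_\rU$, with their natural $\ZZ_\vb$-action.

\subsection{Automorphic Galois representations}
\begin{Th}\label{galois}
For $\tpi\in\mathcal A$ there is a continuous representation $\rho_{\tpi}:G_F\to\GL_N(\Ql)$ with the following properties at every $v\nmid\ell$.
\begin{enumerate}
\item For $w\in W_{F_v}$, the polynomial $Q_w(X)$ acts on $(\tpi_\vb)_\rU$ as the scalar polynomial $\det(1-X\rho_{\tpi}(w))$. If $\vb\nmid M$, then $t(Q_w)$ acts on $\tpi_\vb^{\tK_\vb}$ in the same way.
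\item Let $\tau$ be an irreducible subquotient of $(\tpi_\vb)_\rU$ on which $R_v\neq0$, and let $\tau_v$ be its component at $v$. Then $\rho_{\tpi}|_{G_{F_v}}=\rho_1\oplus\rho_2$, where the characteristic polynomial of $\rho_i(\varphi)$ is the value of $f_i$ on $\tau$, and $\pi(\rho_1)\cong\tau_v$.
\end{enumerate}
\end{Th}
\begin{proof}
Let $\psi=\boxplus_i\mu_i[b_i]$ be the Arthur parameter of $\tpi$, so that $\tpi_\vb$ lies in the local packet $\Pi_{\psi_v}$ (\cite[Theorem 1.5.2]{Art13}, \cite[Theorem 2.5.2]{Mok15}). We view $\psi_v$ as an $N$-dimensional representation of $W_{F_v}\times\mathrm{SL}_2\times\mathrm{SL}_2$, with associated Weil--Deligne representation $\phi_{\psi_v}$. The infinitesimal character is regular, so each $\mu_i$ is regular algebraic and polarizable up to a twist by a power of $|\det|^{1/2}$; compare \cite[\S V.1]{Sch15}. By \cite[Theorem 2.1.1]{BLGGT14} and \cite{Car12}, the $\mu_{i,v}$ are tempered, and a sum $\rho_{\tpi}$ of twists of the associated Galois representations satisfies
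\begin{equation}\label{wd}
\mathrm{WD}(\rho_{\tpi}|_{G_{F_v}})^{F\text{-ss}}\cong\phi_{\psi_v}\otimes|\cdot|^{(N-2n+1)/2}\qquad(v\nmid\ell).
\end{equation}

For an irreducible representation $\pi$ of $\tG_\vb$, let $\nu(\pi)$ be the semisimple $N$-dimensional representation of $W_{F_v}$ underlying its $L$-parameter. The map $\nu$ is compatible with parabolic induction \cite[\S7]{DHKM24}. Moreover $\nu(\pi)=\phi_{\psi_v}^{\rm ss}$ for all $\pi\in\Pi_{\psi_v}$. This is clear at split places, and it is \cite[Proposition 4.1]{Moe09} for symplectic groups.

Here is the standard argument for unitary groups. By compatibility with induction, $\pi\mapsto\operatorname{tr}\nu(\pi)(w)$ is an element $z_w$ of the Bernstein centre. There are corresponding elements for $\GL_N(F_v)$ and for the elliptic endoscopic groups. The tempered character identities \cite[Theorem 3.2.1]{Mok15} and the density of stable tempered characters \cite{Art96} show that the action of $z_w$ commutes with endoscopic and twisted transfer. The character identity for $\psi_v$ at the element $s_{\psi_v}$ then shows that the sum of the characters of the members of $\Pi_{\psi_v}$, with their positive multiplicities, is an eigendistribution for $z_w$ with eigenvalue $\operatorname{tr}\phi_{\psi_v}^{\rm ss}(w)$. Linear independence of characters gives the claim.

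(1) If $(\tpi_\vb)_\rU\neq0$, then $\tpi_\vb$ embeds in $\mathrm{Ind}_\rP^{\tG}\tau$ for an irreducible quotient $\tau$ of $(\tpi_\vb)_\rU$. By \eqref{wd} and the properties of $\nu$, the value of $Q_w$ on $\tau$ is $\det(1-X\rho_{\tpi}(w))$. By Lemma \ref{centre}, $Q_w$ acts by scalars on the whole Jacquet module. The second assertion follows from the same lemma, since a spherical representation has non-zero Jacquet module.

(2) The hypothesis says that no ratio of a root of $f_1$ to a root of $f_2$ lies in $\{1,q_v^{\pm1}\}$. By (1), the Weil group representation in $\mathrm{WD}(\rho_{\tpi}|_{G_{F_v}})$ splits into two parts according to $f_1$ and $f_2$, and the monodromy operator preserves each part. This gives $\rho_1\oplus\rho_2$. The constituents that one irreducible summand of $\psi_v$ contributes to $\phi_{\psi_v}^{\rm ss}$ form an unbroken chain of twists by $|\cdot|$. They therefore lie in the same part, and $\psi_v=\psi_1\oplus\psi_2$ accordingly. Let $\pi_i$ be the irreducible unitary representation with parameter $\phi_{\psi_i}$.

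If $v\neq v^c$, then $\tpi_\vb$ is the normalised induction of $\tau'=\pi_1\otimes\pi_2$. Otherwise $\psi_1^{c,\vee}$ is a summand of $\psi_2$, so $\psi_v=\psi_1\oplus\mathbf 1^{\oplus(N-2n)}\oplus\psi_1^{c,\vee}$ comes from the Levi subgroup $G_\vb$. Then $\tpi_\vb$ is a constituent of the normalised induction of $\tau'=\pi_1$ (\cite[Proposition 2.4.3]{Art13}, \cite[Proposition 3.4.4]{Mok15}, and their proofs). In both cases apply the geometric lemma \cite[2.12]{BZ77} to the induced representation. One term is $\tau'$. In every other term, some cuspidal factor from the first part has been exchanged for one from the second, so the cuspidal support differs from that of $\tau'$. As $\tau\delta_\rP^{-1/2}$ has the cuspidal support of $\tau'$, it equals $\tau'$. By \eqref{wd} this says that $\pi(\rho_1)\cong\tau_v$.
\end{proof}

\section{Congruences with cusp forms}\label{sec-cong}
In this section we prove the following theorem.

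\begin{Th}\label{cong}
For each $a$ there is a finite set $\Pi\subset\mathcal A$ such that every element of $\T^\flat$ that kills $\bigoplus_{\tpi\in\Pi}J(\tpi)$ also kills $H^a(X_K,\sigma)$.
\end{Th}

For finite $\Pi\subset\mathcal A$, define
\[
\mathfrak a_\Pi=\mathrm{Ann}_{\mathcal H}\bigoplus_{\tpi\in\Pi}(\tpi^{\tK}\otimes\sigma_0)^{K_{v_0}},\qquad
\mathfrak b_\Pi=\mathrm{Ann}_{\mathcal H_{\rm full}}\bigoplus_{\tpi\in\Pi}\tpi^{\tK}.
\]

\subsection{Perfectoid Shimura varieties}
Let $C$ be the completion of $\Ql$, and let $\mathfrak m_C\subset\mathcal O_C$ be the maximal ideal. We view complex varieties over $C$, and pull algebraic sheaves back to the associated adic spaces without comment. On \'etale sites of adic spaces we use the $\Lambda$-flat sheaf
\[
\OO=\mathfrak m_C\otimes_{\mathcal O_C}\mathcal O^+/\ell^m.
\]
It has a multiplication without unit, and it is compatible with pullback along finite maps. The factor $\mathfrak m_C$ turns almost isomorphisms into isomorphisms. For instance, the primitive comparison theorem \cite[Theorem 3.13]{Sch13} says that, for a constructible sheaf $\mathcal F$ on a proper variety $T$,
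\begin{equation}\label{prim}
H^i(T,\mathcal F\otimes\OO)=H^i(T,\mathcal F)\otimes_\Lambda\mathfrak m_C/\ell^m\mathfrak m_C.
\end{equation}

Let $\mathcal Y$ be the limit of the minimally compactified Siegel varieties for $\Sp_{2g}$ of principal level $p_0\ell^r$. Let $\HT:\mathcal Y\to\Fl$ be the Hodge--Tate period map. Let $\rP'\subset\Sp_{2g}$ be the stabiliser of $L\otimes\Q$, with unipotent radical $\rU'$, and let $x\in\Fl(C)$ be the unique point fixed by $\rU'(\Q_\ell)$. Call an open set $\Omega\subset\Fl$ \emph{small} if it is a rational subset of an $\Sp_{2g}(\Z_\ell)$-translate of one of the standard affinoids $\Fl_J$ of \cite[\S III.3]{Sch15}. Small sets form a basis, closed under finite intersections. We use three results of Scholze.
\begin{itemize}
\item[(S1)] For small $\Omega$, the space $\HT^{-1}(\Omega)$ is affinoid perfectoid and is the limit of affinoids at finite level \cite[Theorem III.3.18]{Sch15}.
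\item[(S2)] Let $\Gamma_0(\ell^r)\subset\Sp_{2g}(\Z_\ell)$ be the stabiliser of $L^\vee/\ell^r$. For large $r$, the anticanonical loci of a fixed small positive radius are affinoid open subsets of the minimal compactifications of level $\Gamma(p_0)\Gamma_0(\ell^r)$. Each is the preimage of the previous one and is stable under $\Sp_{2g}(\Z/p_0)$. Their limit is affinoid perfectoid, and their preimage in $\mathcal Y$ contains $\HT^{-1}(x)$. See \cite[\S III.2.2 and the proof of Theorem III.3.18]{Sch15}.
\item[(S3)] There is a perfectoid Shimura variety $\mathcal X\to\mathcal Y$ for $\tG$, of tame level $\tK_r^\ell$, and Hecke correspondences away from $\ell p_0$ commute with its map to $\Fl$. For small $\Omega$, the preimage $\mathcal X_\Omega$ is affinoid perfectoid with strongly Zariski closed boundary. Let $I^+(\Omega)\subset\mathcal O^+(\mathcal X_\Omega)$ be the ideal of the boundary, and let $j$ denote the inclusion of the complement of the boundary. Then $\mathcal H_{\rm full}$ acts $\mathcal O^+(\Omega)$-linearly on $I^+(\Omega)$, and equivariantly
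\[
E(\Omega):=H^0(\mathcal X_\Omega,j_!\OO)=\mathfrak m_C\otimes I^+(\Omega)/\ell^m.
\]
Finally, for each $f\in I^+(\Fl_J)$ and $k\geq1$ there is a finite $\Pi\subset\mathcal A$ with $\mathfrak b_\Pi f\subset\ell^kI^+(\Fl_J)$. See \cite[Theorem IV.1.1 and the proofs of Theorems IV.2.1 and IV.3.1]{Sch15}. The last assertion is the statement to which Theorem IV.3.1 is reduced there; we use that holomorphic cusp forms of large weight generate discrete series.
\end{itemize}
The space $\mathcal X$ is built from the images of the minimal compactifications in the Siegel ones. The maps onto these images are finite and are isomorphisms away from the boundary, so they do not affect the cohomology of $j_!\OO$.

\subsection{A vanishing lemma}
The next lemma is a direct consequence of the work of Bhatt--Scholze \cite{BS22}. Similar statements are used in \cite{Bha20,HJ23}.

\begin{Lemma}\label{vanish}
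Let $(T_r)\to(Y_r)$ be a finite morphism of towers of projective $C$-varieties with finite transition maps. Let $\mathcal W_r\subset Y_r$ be affinoid open subsets, each the preimage of the previous one, with affinoid perfectoid limit. Let $\mathcal V_r\subset T_r$ be their preimages. For every constructible $\Lambda$-sheaf $\mathcal F$ on some $T_{r_0}$,
\[
\varinjlim_rH^i(\mathcal V_r,\mathcal F\otimes\OO)=0\qquad(i>0).
\]
In particular, $\mathcal F\mapsto\varinjlim_rH^0(\mathcal V_r,\mathcal F\otimes\OO)$ is exact.
\end{Lemma}
\begin{proof}
Let $f:T'\to T_{r_0}$ be finite. The diamond $\mathcal V'=\varprojlim_r\mathcal V_r\times_{T_{r_0}}T'$ is affinoid perfectoid by \cite[Theorem 10.11]{BS22}; see \cite[Lemma 5.10]{HJ23}. Cohomology commutes with such limits \cite[Proposition 14.9]{Sch17}. So for $\mathcal F=f_*\mathbf F_\ell$ the colimit vanishes for $i>0$, and equals $\mathfrak m_C\otimes\mathcal O^+(\mathcal V')/\ell$ for $i=0$.

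Let $T''\subset T'$ be closed, with open complement $k$. The corresponding $\mathcal V''\subset\mathcal V'$ is Zariski closed, so $\mathcal O^+(\mathcal V')\to\mathcal O^+(\mathcal V'')$ is almost surjective \cite[Theorem 7.4 and Remark 7.5]{BS22}. Hence the lemma holds for $f_*k_!\mathbf F_\ell$. By Zariski's main theorem, it holds for $h_!\mathbf F_\ell$ whenever $h$ is quasi-finite and separated.

A general $\mathcal F$ is an iterated extension of extensions by zero of $\mathbf F_\ell$-local systems $\mathcal L$ on connected locally closed subvarieties. Choose a finite \'etale cover $h$, of degree prime to $\ell$, on which $\mathcal L$ is unipotent. Then $\mathcal L$ is a direct summand of $h_*h^*\mathcal L$, which is an iterated extension of copies of $h_*\mathbf F_\ell$.
\end{proof}

\subsection{Cohomology with supports}
Let $\tX$ be the symmetric domain of $\tG$, of complex dimension $d$. Write $K=K_{p_0}K^{p_0}$. Let
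\[
S_r=\tG(\Q)\backslash\tX\times\tG(\A_f)/K^{p_0}\tK_r,
\]
with minimal compactification $j:S_r\to S_r^*$. Because of the level at $p_0$, the group $\tG(\Q)$ acts freely here. So $S_r$ is smooth, and $\sigma$ defines a complex of local systems on it. Everything is equivariant for the finite group $\Delta=K_{p_0}/K_{r,p_0}$, which need not act freely.

An element of $\mathcal H$ is a linear combination of characteristic functions of $\tK$-bi-invariant sets stable under conjugation by $K$. Each such set defines a $K$-equivariant finite \'etale correspondence at level $\tK_r$. Its quotient by $K^{p_0}$ is a $\Delta$-equivariant correspondence on $S_r$, on which the two pullbacks of $\sigma$ are identified. It extends to a finite correspondence on $S_r^*$. In this way $\mathcal H$ acts by pullback and trace.

For $b\geq1$, let $Z\subset\Fl$ be the locus in the big cell centred at $x$ where all the standard coordinates have absolute value strictly less than $|\ell|^b$. It is closed and $K_\ell$-stable, and its complement is quasi-compact. As $b$ grows, these sets shrink to $\{x\}$. By compactness of the constructible topology, we can fix $b$ so that $\HT^{-1}(Z)$ lies over the anticanonical locus of (S2). The stabiliser of $Z$ is open. So for large $r$ the preimage of $Z$ descends to a closed subset $Z_r\subset S_r^*$, stable under $\Delta$ and under the Hecke correspondences. Define the $\mathcal H$-module
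\[
M_r=H_a\bigl(\Delta,R\Gamma_{Z_r}(S_r^*,j_!\sigma^\vee\otimes\OO)[2d]\bigr),
\]
where $H_a(\Delta,-)$ is group hyperhomology.

\begin{Prop}\label{supports}
Every element of $M_r$ is killed by $\mathfrak a_\Pi^\dagger$ for some finite $\Pi\subset\mathcal A$.
\end{Prop}
\begin{proof}
Call an $\mathcal H$-module \emph{classical} if all its elements have this property. Subquotients, direct sums and filtered colimits of classical modules are classical.

\emph{Step 1.} For small $\Omega$, we show that each element of $E(\Omega)$ is killed by some $\mathfrak b_\Pi$. Suppose first that $\Omega$ is a rational subset of $\Fl_J$. The boundary of $\mathcal X_\Omega$ is the corresponding rational subset of the boundary of $\mathcal X_{\Fl_J}$. So $I^+(\Omega)[1/\ell]$ is the closure of the $\mathcal O(\Omega)$-span of $I^+(\Fl_J)$. An element of $I^+(\Omega)$ is thus congruent modulo $\ell^m$ to a finite sum $\ell^{-k}\sum s_if_i$, with $s_i\in\mathcal O^+(\Omega)$ and $f_i\in I^+(\Fl_J)$. Apply (S3) to the $f_i$ with exponent $m+k$. A general small $\Omega$ is covered by the finitely many sets $\Omega\cap\Fl_J$, which are rational in $\Fl_J$, and $E(\Omega)$ injects into $\prod_JE(\Omega\cap\Fl_J)$.

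\emph{Step 2.} Consider the tower of minimal compactifications of levels $K_{v_0}\tK_s$. For small $\Omega$ and large $s$, let $\Omega_s$ be the corresponding affinoid at this level. Put
\[
E_0(\Omega)=\varinjlim_sH^0(\Omega_s,j_!\sigma_0^\vee\otimes\OO)\subset E(\Omega)\otimes\sigma_0^\vee.
\]
By (S1) and Lemma \ref{vanish}, the colimits of the higher cohomology groups vanish. The trace map from level $\tK_s$ is a surjection of constructible sheaves onto $j_!\sigma_0^\vee/\ell^m$. So by the same lemma $E_0(\Omega)$ is the image of the operator
\[
\mathrm{Nm}=\sum_{k\in K_{v_0}/K_{r,v_0}}k\otimes k\ \in\ \mathcal H_{\rm full}\otimes\End(\sigma_0^\vee).
\]
Given $f\in E(\Omega)\otimes\sigma_0^\vee$, choose $\Pi$, stable under contragredients, so that $\mathfrak b_\Pi$ kills the coordinates of $f$. If $h\in\mathfrak a_\Pi^\dagger$, then $h$ kills $(\tpi^{\tK}\otimes\sigma_0^\vee)^{K_{v_0}}$ for all $\tpi\in\Pi$. So the matrix entries of $h\circ\mathrm{Nm}$ lie in $\mathfrak b_\Pi$, and $h\,\mathrm{Nm}(f)=0$. Hence $E_0(\Omega)$ is classical.

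\emph{Step 3.} The profinite group $\mathcal K=K^{p_0}\tK_r/K_{v_0}\tK_r^\ell$ acts on the tower of Step 2, with quotient $S_r^*$. Choose a finite cover of $\Fl$ by small sets, permuted by $\mathcal K$, with a $\mathcal K$-stable subfamily whose union is $\Fl\setminus Z$. Let $\check C^\bullet$ be the kernel of the restriction map between the \v Cech complexes of $E_0$ for the two families. Its terms are finite sums of modules $E_0(\Omega)$. By the vanishing in Step 2, it computes the colimit along the tower of the cohomology of $j_!\sigma_0^\vee\otimes\OO$ with supports over $Z$.

The tower is Galois over $S_r$, and our sheaves vanish on the boundary. Checking on stalks, we see that Hochschild--Serre descent holds for them. As $\sigma_1$ is constant on the tower, we get
\[
R\Gamma_{Z_r}(S_r^*,j_!\sigma^\vee\otimes\OO)\cong C^\bullet_{\rm cts}(\mathcal K,\check C^\bullet\otimes\sigma_1^\vee)
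\]
in the derived category of $\Lambda[\Delta]$-modules. The maps defining this isomorphism are natural in the sheaf and compatible with finite pushforward. So they commute with the pullback and trace maps that define the Hecke operators.

On the right, $\mathcal H$ acts on the complex itself, and all terms are classical. The same holds after tensoring over $\Lambda[\Delta]$ with a free resolution of $\Lambda$. Thus $M_r$ is a subquotient of a classical module.
\end{proof}

\subsection{Extending classes from the cusps}
The zero-dimensional cusps of $S_r^*$ attached to $\rP$ form the set $\rP(\Q)\backslash\tG(\A_f)/K^{p_0}\tK_r$. Let $\Sigma_r$ be the subset of those represented by elements of $\tG(\A_f^\ell)\times\rP(\Q_\ell)$. It is stable under $\Delta$ and under the Hecke correspondences. Such a representative defines a cusp of $\mathcal Y$ attached to $\rP'$ and fixed by $\rU'(\Q_\ell)$. Its image under $\HT$ is therefore $x$. So $\Sigma_r\subset Z_r$. Put
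\[
B_r=H^a\bigl(\Delta,R\Gamma(\Sigma_r,Rj_*\sigma)\bigr).
\]
These finite $\mathcal H$-modules form a direct system.

\begin{Prop}\label{cusps}
Every element of $\varinjlim_rB_r$ is killed by $\mathfrak a_\Pi$ for some finite $\Pi\subset\mathcal A$.
\end{Prop}
\begin{proof}
Let $\alpha\in B_r$, and fix $\varpi\in\mathfrak m_C$ with $\varpi^3=\ell$.

\emph{Extension.} Divide the affinoids of (S2) by $\Sp_{2g}(\Z/p_0)$. The limit is still affinoid perfectoid, since the invariants of a finite group in a perfectoid algebra are perfectoid (\cite[Theorem 3.3.25]{KL16}; see also \cite[\S5]{HJ23}). The group $K$ preserves $L$ and $L^\vee$, so $K\tK_s\subset\Sp_{2g}(\widehat\Z^\ell)\Gamma_0(\ell^s)$. Hence the tower $\overline S_s=S_s^*/\Delta$ is finite over the Siegel tower of these levels, and Lemma \ref{vanish} applies to the preimages $\overline{\mathcal V}_s\subset\overline S_s$ of the anticanonical loci. Let $\mathcal V_s\subset S_s^*$ be the preimage of $\overline{\mathcal V}_s$. Then $\Sigma_s\subset Z_s\subset\mathcal V_s$.

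Let $f:S_r^*\to\overline S_r$ be the quotient map, and let $\mathcal F=R\Gamma(\Delta,f_*Rj_*\sigma)$. This complex of sheaves on $\overline S_r$ is bounded below and has constructible cohomology sheaves $\mathcal F^i$. We have $B_r=H^0(f(\Sigma_r),\mathcal F^a)$. By Lemma \ref{vanish},
\[
\varinjlim_sH^a(\overline{\mathcal V}_s,\mathcal F\otimes\OO)=\varinjlim_sH^0(\overline{\mathcal V}_s,\mathcal F^a\otimes\OO).
\]
The sheaf $\mathcal F^a$ surjects onto its restriction to the finite set $f(\Sigma_r)$. By exactness, $\varpi\alpha$ lifts to $H^a(\overline{\mathcal V}_s,\mathcal F\otimes\OO)$ for some large $s$. The pullback of $\mathcal F$ to $S_s^*$ maps $\Delta$-equivariantly to $Rj_*\sigma$, by adjunction and base change. We obtain a class
\[
\tilde\alpha\in H^a\bigl(\Delta,R\Gamma(\mathcal V_s,Rj_*\sigma\otimes\OO)\bigr)
\]
whose restriction to $\Sigma_s$ is $\varpi\alpha$. From now on $\alpha$ denotes the image in $B_s$.

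\emph{Duality.} The Verdier dual of $Rj_*\sigma$ is $j_!\sigma^\vee[2d]$, where we ignore Tate twists. So
\[
\Hom(B_s,\Lambda)=H_a\bigl(\Delta,R\Gamma_{\Sigma_s}(S_s^*,j_!\sigma^\vee)[2d]\bigr).
\]
The pairing is induced by $Rj_*\sigma\otimes^Lj_!\sigma^\vee\to j_!\Lambda$ and the trace on $H^{2d}_c(S_s,\Lambda)$, and the adjoint of $h\in\mathcal H$ is $h^\dagger$. Enlarging the support and applying $\varpi:\Lambda\to\OO$ gives an $\mathcal H$-linear map
\[
\Hom(B_s,\Lambda)\to M_s,\qquad\beta\mapsto\tilde\beta.
\]
Cohomology with supports in $Z_s$ can be computed on the open neighbourhood $\mathcal V_s$. So we can multiply elements of $M_s$ by $\tilde\alpha$, forget the support, and apply \eqref{prim} and the trace. This defines an additive map $\langle\tilde\alpha,-\rangle:M_s\to\mathfrak m_C/\ell^m\mathfrak m_C$. The product of $\tilde\alpha$ with a class supported on $\Sigma_s$ depends only on the restriction of $\tilde\alpha$ to $\Sigma_s$. Therefore
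\[
\langle\tilde\alpha,\tilde\beta\rangle=\varpi^2\beta(\alpha)\qquad\text{for all }\beta.
\]
By Proposition \ref{supports} we can choose $\Pi$ so that $\mathfrak a_\Pi^\dagger$ kills the finitely many classes $\tilde\beta$. For $h\in\mathfrak a_\Pi$ and any $\beta$ we get
\[
\varpi^2\beta(h\alpha)=\varpi^2(h^\dagger\beta)(\alpha)=\langle\tilde\alpha,h^\dagger\tilde\beta\rangle=0.
\]
The map $\varpi^2:\Lambda\to\mathfrak m_C/\ell^m\mathfrak m_C$ is injective, so $h\alpha=0$.
\end{proof}

Note that the extension $\tilde\alpha$ was not required to be compatible with Hecke operators.

\begin{proof}[Proof of Theorem \ref{cong}]
Write $\tX$ as a tube domain $\rU(\R)+i\mathcal D$, where $\mathcal D=G(\R)/K_\infty$ is a cone. A cusp attached to $\rP$ has a basis of punctured neighbourhoods that are quotients, by its stabiliser in $\rP(\Q)$, of the sets $\rU(\R)+iy\mathcal D_0$ with $y\gg0$. Here $\mathcal D_0\subset\mathcal D$ is an invariant convex core \cite[Chapter III, \S6]{AMRT10}. These sets are contractible, like $\tX$. Hence
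\[
B_r=H^a(K/K_r,C^\bullet(\mathcal N_r)\otimes\sigma),\qquad
\mathcal N_r=\rP(\Q)\backslash\tX\times\tG(\A_f^\ell)\times\rP(\Q_\ell)\tK_{r,\ell}/\tK_r,
\]
compatibly with $r$ and $\mathcal H$, where $C^\bullet$ denotes singular cochains.

The image $\mathcal N_r^1$ of $\tX\times\rP(\A_f)$ is open, closed and $K$-stable in $\mathcal N_r$. Define $B_r^1$ by the same formula, using $\mathcal N_r^1$. The maps $\tX\to X^G$ and $\rP\to G$ give a map $\mathrm{pr}:\mathcal N_r^1\to X_{K_r}$. We obtain maps, compatible with $r$,
\[
B_r\xrightarrow{\ \mathrm{res}\ }B_r^1\xleftarrow{\ \mathrm{pr}^*\ }H^a(X_K,\sigma).
\]
The first is surjective. The second is injective, because the composite of $\mathrm{pr}$ with the $K$-equivariant map $G(\Q)\backslash i\mathcal D\times G(\A_f)/K_r\to\mathcal N_r^1$ is a bundle with fibre $\R_{>0}$.

Let $z\in\T^+$ and $h=t(z)$. The operator $h$ acts on cochains as $\sum_yh(y)\,y$, and the coset representatives $y$ can be chosen in $\rP(\A_f)$. The same formula defines an operator on $B_r^1$ that commutes with $\mathrm{res}$. On classes pulled back by $\mathrm{pr}$ it acts as $\mathcal S(h)=z$.

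Given $\gamma\in H^a(X_K,\sigma)$, choose $\alpha\in B_r$ with $\mathrm{res}(\alpha)=\mathrm{pr}^*\gamma$. By Proposition \ref{cusps}, after increasing $r$ some $\mathfrak a_\Pi$ kills $\alpha$. If $t(z)\in\mathfrak a_\Pi$, then $\mathrm{pr}^*(z\gamma)=0$, so $z\gamma=0$. One $\Pi$ serves for the finitely many $\gamma$. Finally, suppose that $z\in\T^\flat$ kills $J(\tpi)$ for all $\tpi\in\Pi$. For large $k$, the element $u^kz$ comes from an element of $\T^+$ that $t$ maps into $\mathfrak a_\Pi$. Since $u$ acts invertibly on $H^a(X_K,\sigma)$, the theorem follows.
\end{proof}

\section{Local-global compatibility at \texorpdfstring{$p\neq\ell$}{p different from l}}
\subsection{Formulation of local-global compatibility}
\begin{Def}
Let $v\nmid\ell$, and let $\sigma_v$ be a smooth $K_v$-module, finite free over $\Z_\ell$. Let $\mathfrak X(\sigma_v)$ be the set of continuous $\rho:G_{F_v}\to\GL_n(\Ql)$ with $(\pi(\rho)\otimes\sigma_v)^{K_v}\neq0$.

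Consider words $\omega$ in the elements of $G_{F_v}$ and in letters $x_1,\dots,x_s$, and take a variable $\lambda_{j,\omega}$ for each word and each $1\leq j\leq n$. A polynomial $\Theta\in\Z_\ell[\lambda_{j,\omega}]$ is a \emph{$\sigma_v$-identity} if it vanishes at $\lambda_{j,\omega}=\operatorname{tr}\wedge^j\omega(\rho;x_1,\dots,x_s)$ for all $\rho\in\mathfrak X(\sigma_v)$ and all matrices $x_i\in M_n(\Ql)$.

A determinant $D$ of $G_F$ \emph{satisfies} $\Theta$ if $\Theta$ vanishes at $\lambda_{j,\omega}=\lambda_j^D(\omega(g_1,\dots,g_s))$ for all $g_1,\dots,g_s\in G_F$.
\end{Def}

The letters $x_i$ let these identities detect monodromy. For example, suppose that $y\in\Z_\ell[G_{F_v}]$ has rank at most $k$ in every $\rho\in\mathfrak X(\sigma_v)$. A determinant satisfying all $\sigma_v$-identities then has $\lambda_j^D(gy)=0$ for all $j>k$ and $g\in G_F$.

\begin{Th}\label{main}
Let $F$ be totally real or CM. Let $K=\prod_vK_v$ be a compact open subgroup of $\GL_n(\A_F^\infty)$, and let $\sigma$ be a coefficient system. Let $H$ be $H^a(X_K,\sigma)$ or $H^a_c(X_K,\sigma)$, and let $A$ be the image of $\T$ in $\End(H)$.
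\begin{enumerate}
\item There is a unique continuous $n$-dimensional determinant $D$ of $G_F$ over $A$ with $D(1-Xw)=P_w(X)$ for all finite places $v\nmid\ell$ and all $w\in W_{F_v}$.
\item Let $v\nmid\ell$ and suppose that $\sigma=\sigma_v\otimes_{\Z_\ell}\sigma^v$, with $\sigma_v$ as above and $K_v$ acting trivially on the coefficient system $\sigma^v$. Then $D$ satisfies every $\sigma_v$-identity.
\end{enumerate}
\end{Th}

\subsection{The proof}
Uniqueness follows from the density of the Weil groups. Until \S\ref{compact} we take $H=H^a(X_K,\sigma)$. Choose data as in \S\ref{setup}, with $v_0=v$ and $\sigma_0=\sigma_v$ in the situation of (2).

\subsubsection{A determinant of dimension $N$}
Take $\Pi$ as in Theorem \ref{cong}, and discard the $\tpi$ with $J(\tpi)=0$. Let $\tA$ be the image of $\T^\flat$ in $\End(\bigoplus_\Pi J(\tpi))$. The action of $\T^\flat$ on $H$ factors through $\tA$.

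By Theorem \ref{galois}(1), the algebras $\T^+_\vb$ with $\vb\nmid M\ell$ act by scalars on each $J(\tpi)$. They generate a $\Z_\ell$-subalgebra $\tA_0\subset\prod_\Pi\mathcal O_E$, for some finite extension $E/\Q_\ell$, and such a subalgebra is closed. By density and (D1), the $\rho_{\tpi}$ define a continuous determinant $\tD$ of $G_F$ over $\tA_0\subset\tA$. By Theorem \ref{galois}(1) again,
\begin{equation}\label{big}
\tD(1-Xw)=Q_w(X)\ \text{ in }\tA[X],\qquad\text{for all }v\nmid\ell p_0\text{ and }w\in W_{F_v}.
\end{equation}

\subsubsection{Twisting, and the proof of (1)}
Let $\chi:G_F\to\Gamma$ cut out the cyclotomic $\Z_\ell$-extension. It is invariant under $c$ and is unramified at the infinite places and at all $v\nmid\ell$. For $v\nmid\ell$ and $w\in W_{F_v}$, we have $\chi(w)\neq1$ whenever $\mathrm{val}(w)\neq0$.

Let $\Gamma_k=\Gamma/\Gamma^{\ell^k}$, and let $\theta=\chi\circ\Art\circ\det:G(\A_f)\to\Lambda[\Gamma_k]^\times$. This character is trivial on $G(\Q)$. So multiplication by $\theta$ identifies $\mathcal C^\bullet\otimes\Lambda[\Gamma_k]$ with its twist by $\theta$. Let $\sigma^{(k)}=\sigma\otimes\Lambda[\Gamma_k]$, with $K$ acting on the second factor by $\theta^{-1}$. Then
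\[
H^a(X_K,\sigma^{(k)})\cong H\otimes_\Lambda\Lambda[\Gamma_k].
\]
By Lemma \ref{local}(2), $P_w(X)$ acts on this group as $P_w(\chi(w)X)\in A[\Gamma_k][X]$.

Apply the construction of $\tD$ to $\sigma^{(k)}$, with the same $v_0$, $\sigma_0$, $p_0$ and $M$, and push the result forward to $A[\Gamma_k]$. By \eqref{big} and density, these determinants are compatible as $k$ varies. Their limit is a continuous determinant $\tD_\infty$ over $A[[\Gamma]]$ with
\begin{equation}\label{twisted}
\tD_\infty(1-Xw)=P_w(\chi(w)X)\,(1-\epsilon(w)X)^{N-2n}\,P_{cw^{-1}c^{-1}}\bigl(\chi(w)^{-1}\epsilon(w)^{N-2n+1}X\bigr)
\end{equation}
for $v\nmid\ell p_0$ and $w\in W_{F_v}$.

Lemma \ref{key} now gives a continuous determinant $D$ over $A$ with $D(1-Xw)=P_w(X)$ for $v\nmid\ell p_0$ and $\mathrm{val}(w)\neq0$. By Lemma \ref{local}(1), both sides factor through a finite quotient of $W_{F_v}$. Every element of that quotient has a lift of non-zero valuation, so the equality holds for all $w\in W_{F_v}$. A second choice of $p_0$ gives the same $D$, by density, and covers the places above the first choice. This proves (1).

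\subsubsection{Proof of (2)}
Fix a $\sigma_v$-identity $\Theta$ and elements $g_1,\dots,g_s\in G_F$. Write $R=R_v$. There is a universal relation $\mathrm{Res}(f_1,f_2)=a_1f_1+a_2f_2$. Put
\[
e=a_2(\varphi)f_2(\varphi)/\mathrm{Res}(f_1,f_2)\ \in\ \ZZ_\vb[1/R][G_{F_v}].
\]
For a word $\omega=y_1\cdots y_i$, let $\omega^e=ey_1ey_2\cdots ey_ie$, with each letter $x_j$ replaced by $g_j$. By (D1), there is an exponent $b'$ such that
\[
\xi=R^{b'}\,\Theta\bigl(\lambda_j^{\tD}(\omega^e)\bigr)
\]
is given by a fixed polynomial over $\Z_\ell$ in the coefficients of $f_1$ and $f_2$ and in finitely many values $\lambda_j^{\tD}(g)$, $g\in G_F$. We use this polynomial to define $\xi\in\tA$.

We claim that $R^b\xi=0$ in $\tA$, with $b$ depending only on $N$. Let $b$ bound the lengths of the Jacquet modules of irreducible representations of $\tG_\vb$; such a bound follows from \cite[2.8 and 2.12]{BZ77}. Split $J(\tpi)$ into generalised eigenspaces for $\ZZ_\vb$. On those where the eigenvalue of $R$ is zero, $R^b=0$.

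Consider an eigenspace on which $R$ is invertible. The product $f_1f_2$ acts by scalars, by Theorem \ref{galois}(1). By the uniqueness in Hensel's lemma, so do $f_1$ and $f_2$. As the eigenspace is non-zero, $(\tpi_\vb)_\rU$ has an irreducible subquotient $\tau$ with this eigencharacter and with $(\tau_v\otimes\sigma_v)^{K_v}\neq0$. By Theorem \ref{galois}(2), $\rho_{\tpi}|_{G_{F_v}}=\rho_1\oplus\rho_2$ with $\rho_1\in\mathfrak X(\sigma_v)$, and $e$ acts as the projector onto $\rho_1$. Let $x_i$ be the endomorphism $e\rho_{\tpi}(g_i)e$ of the space of $\rho_1$. Then $\rho_{\tpi}(\omega^e)=\omega(\rho_1;x_1,\dots,x_s)\oplus0$. Since $\Theta$ is a $\sigma_v$-identity, $\xi$ vanishes on this eigenspace. This proves the claim.

The claim applies to every $\sigma^{(k)}$, with the same $b$ and $b'$. So $R^b\xi=0$ in $A[[\Gamma]]$, where now $\xi$ is formed with $\tD_\infty$, and $f_1$, $f_2$, $R$ with the twisted polynomials in \eqref{twisted}.

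Put $V=\chi(\varphi)$. Modulo a maximal ideal of $A$, the roots of $f_1$ lie in $\overline{\mathbf F}_\ell^\times V$, and those of $f_2$ lie in $\overline{\mathbf F}_\ell^\times\cup\overline{\mathbf F}_\ell^\times V^{-1}$. As $V$ is transcendental, $R$ is non-zero modulo each maximal ideal of $A$. Since $A[[\Gamma]]$ is a power series ring over the Artinian ring $A$, it follows that $R$ is a non-zero-divisor. We may thus work in $A[[\Gamma]][1/R]$, which contains $A[[\Gamma]]$ and in which $\Theta(\lambda_j^{\tD_\infty}(\omega^e))=0$.

By (1), \eqref{twisted} and density, $\tD_\infty=D_1D_2$, where
\[
D_1=D\otimes\chi,\qquad D_2=\epsilon^{\oplus(N-2n)}\oplus\bigl(D^{c,\vee}\otimes\epsilon^{N-2n+1}\chi^{-1}\bigr).
\]
The characteristic polynomial of $\varphi$ under $D_i$ is $f_i$. By (D2), $e-1\in\ker D_1$ and $e\in\ker D_2$. Hence $\tD_\infty(1-X\omega^e)=D_1(1-X\omega(g_1,\dots,g_s))$. So $\Theta(\lambda_j^{D_1}(\omega(g_1,\dots,g_s)))=0$ in $A[[\Gamma]]$. Applying the augmentation $A[[\Gamma]]\to A$ gives (2).

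\subsubsection{Compact supports}\label{compact}
Let $H=H_c^a(X_K,\sigma)$, and write $\sigma=\sigma_0\otimes\sigma_1$ as before. Choose a neat open normal subgroup $K'\subset K$ that contains $K_{v_0}$ and acts trivially on $\sigma_1$. The ring $\Lambda[K/K']$ is self-injective. So, without changing $H$, we may replace $\sigma_1$ by a long initial segment of a right resolution by finite free $\Lambda[K/K']$-modules. Derived invariants and coinvariants under $K/K'$ then agree.

The group $G(\Q)$ acts on the orientations of $X^G$ by $\mathrm{sgn}(\mathrm N_{F/\Q}\det)^{n+1}$. This is the restriction of the character $\eta=(\epsilon\circ\Art\circ\det)^{n+1}$ of $G(\A_f)$. Poincar\'e duality on $X_{K'}$ therefore gives a perfect pairing between $H$ and
\[
H'=H^{\dim X^G-a}(X_K,\sigma^\vee\otimes\eta).
\]
By Lemma \ref{local}(2) and (3), the adjoint of $P_w(X)$ is $P_{w^{-1}}(\epsilon(w)^iX)$, for an integer $i$ independent of $v$ and $w$. Let $D'$ be the determinant attached to $H'$. Then $D=D'^\vee\otimes\epsilon^i$ satisfies (1). It satisfies (2) because $\rho\mapsto\rho^\vee\otimes\epsilon^i$ maps $\mathfrak X(\sigma_v^\vee)$ to $\mathfrak X(\sigma_v)$, so that transposition turns a $\sigma_v$-identity for $D$ into a $\sigma_v^\vee$-identity for $D'$. This completes the proof of Theorem \ref{main}. \qed

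\subsection{Consequences}
\begin{proof}[Proof of Theorem \ref{intro}]
Let $K$ be neat, let $K'\subset K$ be open and normal, and let $\sigma$ be a coefficient system. The object $R\Gamma_{(c)}(X_{K'},\sigma)$ is represented by a bounded complex $\mathcal E$ of finite projective $\Lambda[K/K']$-modules, and
\[
\End_{D(\Lambda[K/K'])}(\mathcal E)=H^0_{(c)}(X_K,\sigma\otimes\mathcal E^\vee),
\]
with $\T$ acting by composition. So the image of $\T$ in this endomorphism ring is one of the algebras $A$ of Theorem \ref{main}.

Take $K'=K$ and $\sigma=\Lambda$. Part (1) of Theorem \ref{main} gives \eqref{lgc}. For $v\notin S_{\rm bad}$ and trivial $\sigma_v$, all members of $\mathfrak X(\sigma_v)$ are unramified. Part (2) then gives $\lambda^D_j(gh)=\lambda^D_j(g)$ for all $g\in G_F$ and all $h$ in an inertia group at $v$. So $D$ factors through $G_{F,S_{\rm bad}}$. By density and (D1), $D$ is defined over the subalgebra generated by the $\ZZ_v$ with $v\notin S_{\rm bad}$, and hence over the one generated by the $\ZZ_v$ with $v\notin S_{\rm avoid}$. The Hecke algebras acting on cohomology and on interior cohomology are quotients of the derived ones, and $D$ passes to quotients and localisations.
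\end{proof}

\begin{Rem}
By uniqueness, the determinants are compatible as $m$ and $K_\ell$ vary. They therefore pass to the Hecke algebras of cohomology with $\Z_\ell$-coefficients, in any weight, and of completed cohomology.
\end{Rem}

\begin{proof}[Proof of Corollary \ref{cor}]
By the preceding proof and Theorem \ref{main}, $A$ carries a determinant $D$ satisfying \eqref{lgc} and all $\sigma_v$-identities. It comes from a representation $\rho_A$ by \cite[Theorem 2.22]{Che14}. Let $w_1,\dots,w_k\in G_{F_v}$, and let $Y\subset M_{n,\Z_\ell}^k$ be the reduced Zariski closure of the points $(\rho(w_i))_i$ with $\rho\in\mathfrak X(\sigma_v)$. We must show that $(\rho_A(w_i))_i\in Y(A)$.

Choose $g_1,\dots,g_s\in G_F$ whose images generate $M_n(A)$, and let $y$ be the $A$-point $(\rho_A(w_i),\rho_A(g_j))$ of $M_n^{k+s}$. The scheme $M_n^{k+s}$ maps to the affine scheme of $n$-dimensional determinants of the free algebra on $k+s$ letters, whose ring of functions is generated by the $\lambda_{j,\omega}$. Over the absolutely irreducible locus this map is a $\mathrm{PGL}_n$-torsor \cite[Corollary 2.23]{Che14}. Choose a principal open subset $\{\delta\neq0\}$ of that locus containing the image of $y$. The closed subscheme $Y\times M_n^s$ is $\mathrm{PGL}_n$-stable. By descent, over $\{\delta\neq0\}$ it is cut out by polynomials $\Theta$ in the $\lambda_{j,\omega}$. Each $\delta\Theta$ is a $\sigma_v$-identity, so it vanishes at $y$. As $\delta(y)$ is a unit, $y$ lies on $Y\times M_n^s$.
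\end{proof}

\end{document}
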